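\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ot}{\widetilde O}
\newcommand{\CK}{C_{\mathsf{KLS}}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}

\title{Sampling at the cost of an interior-point method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Newton-Langevin diffusion converges to every strictly log-concave target at the same rate, but it is costly to discretize because its metric moves. We show that the metric can be frozen: the average of the inverse Hessian at $O(\log d)$ random points is a constant preconditioner with a universal Poincar\'e constant. Combined with a kinetic process that needs no time discretization, this gives an affine-invariant sampler that relies on self-concordance alone. Given any $\nu$-self-concordant barrier for a convex set in $\R^d$ and a point near the central path, it samples the uniform or an exponential distribution on the set with $\Ot(\sqrt{\nu+d})$ Hessian and $\Ot(d\sqrt{\nu+d})$ gradient evaluations. The dependence on the accuracy is polylogarithmic, and there is none on conditioning. For $\nu\asymp d$, earlier bounds for general barriers are at least quadratic in $d$. For a self-concordant potential and a warm start, $O(\log d)$ Hessians and $\Ot(d)$ gradients suffice.
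\end{abstract}

\section{Introduction}

Many guarantees for log-concave sampling are modelled on guarantees for convex optimization. One of the strongest results on the optimization side has only partial counterparts. Nesterov and Nemirovskii~\cite{NN94} showed that a linear function can be minimized over any convex set in $\Ot(\sqrt\nu)$ Newton steps, given nothing more than an oracle for a $\nu$-self-concordant barrier. Their method is affine invariant, so it does not care how badly the set is scaled.

The sampling analogue of Newton's method for a target $\pi\propto e^{-V}$ on $\R^d$ is the \emph{Newton-Langevin diffusion}
\begin{equation}\label{eq:nld}\tag{$\mathsf{NLD}$}
X_t=\nabla V^\star(Y_t),\qquad \D Y_t=-\nabla V(X_t)\,\D t+\sqrt2\,[\nabla^2V(X_t)]^{1/2}\,\D B_t ,
\end{equation}
a special case of the mirror-Langevin diffusion of~\cite{ZPFP20}. Chewi, Le Gouic, Lu, Maunu, Rigollet and Stromme~\cite{CLLMRS20} deduced from the Brascamp-Lieb inequality that it contracts the chi-squared divergence at rate $e^{-2t}$, whatever the target. By taking $V$ to be a small multiple of a barrier, they applied this to convex bodies. They asked how to discretize the diffusion, and whether accelerated samplers can be made scale invariant too.

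The difficulty is that the metric moves. Self-concordance bounds the variation of the Hessian in operator norm, while comparing two Gaussian steps requires a bound in Frobenius norm. Algorithms that follow the metric therefore take very short steps or assume more about the barrier. The usual alternative is to estimate the covariance of the target and use it as a fixed preconditioner, but this takes about $d$ samples.

\medskip\noindent{\bf Our contributions.}
We show that a fixed preconditioner can be read off from very few Hessians. For every strictly log-concave $\pi$, the average of $(\nabla^2V)^{-1}$ over $O(\log d)$ independent samples dominates the covariance of $\pi$ up to a universal factor (Theorem~\ref{thm:freeze}). So the metric of~\eqref{eq:nld} may be replaced by a constant matrix without losing its universal rate, and Euclidean acceleration becomes available. When $V$ is self-concordant, the same matrix also defines an ellipsoid that fits inside a level set of $V$. This bounds the number of gradients needed to simulate the accelerated dynamics.

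Our main result is Theorem~\ref{thm:barrier}. For \emph{any} $\nu$-self-concordant barrier, we sample the uniform or an exponential distribution on its domain, with no warm start, using
\[
\Ot(\sqrt{\nu+d})\ \text{Hessians}\qquad\text{and}\qquad \Ot(d\sqrt{\nu+d})\ \text{gradients}.
\]
For $\nu\ge d$, the first number is the iteration count of the classical path-following method. The second is the number of gradients needed to form its Hessians by finite differences. In this sense, sampling costs no more than an interior-point method. When $\nu=O(d)$, the total is $\Ot(d^{3/2})$ queries. To our knowledge, this is the first subquadratic bound for general barriers in that regime.

For a self-concordant potential, we need $\Ot(d^{3/2})$ queries from the minimizer (Theorem~\ref{thm:cold}). From a warm start we need $O(\log d)$ Hessians and $\Ot(d)$ gradients (Theorem~\ref{thm:warm}). These results answer both questions of~\cite{CLLMRS20} for self-concordant targets, by freezing~\eqref{eq:nld} instead of following it. We do not claim that the bounds are optimal, and they do not cover a convex body given only by a separation oracle; see Section~\ref{sec:open}.

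\medskip\noindent{\bf Related work.}
Discretizations of mirror-Langevin diffusions are studied in~\cite{ZPFP20,AC21,SWW24}. The Dikin walk~\cite{KN12} was extended to general barriers in~\cite{Nar16,LLV20,GKMSZ24}. The closest earlier result is the sampling interior-point method of Kook and Vempala~\cite{KV24}. It handles cold starts in at least $d\max(d,\nu)$ steps, each of which evaluates a Hessian, and it needs strong self-concordance and further conditions on the barrier. For explicitly given polytopes there are sharper analyses and other algorithms~\cite{LV18,GKV24,CK26,GSTY26}, which use the form of the constraints.

Without a barrier, Liu, Peng, Stepin and Tang~\cite{LPST26} sample a body with $\Ot(d^2\sqrt L)$ membership queries from a warm start, if it contains the unit ball and has covariance at most $LI_d$. They use the reflected kinetic dynamics analyzed by Eberle and L\"orler~\cite{EL26}. Our Proposition~\ref{prop:implement} is a first-order counterpart of their sampler, and we regard it as a tool. They also show that isotropic rounding takes $\widetilde\Theta(d^3)$ membership queries. Our algorithm never rounds the target.

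The kinetic process below is a variant of the bouncy particle sampler~\cite{BVD18}, with noisy gradients as in~\cite{PGCP17} and randomized bounces as in~\cite{MDS20}. Accelerated $L^2$ rates go back to~\cite{CLW23,LW22}. We use the modified norm of~\cite{DMS15}, whose use for accelerated rates we take from~\cite{FLL26}. Our cooling schedules follow~\cite{CV18,LV18,KV24}, and updating one half of an ensemble from the other is a standard device in ensemble samplers. We also rely on the recent resolution of the Kannan-Lov\'asz-Simonovits (KLS) conjecture; see~\cite{BKL26,BK26}.

\medskip\noindent{\bf Notation.}
We assume $d\ge3$ and write $|\cdot|$ for the Euclidean norm and $\preceq$ for the Loewner order. The letters $C,c$ denote universal constants. The notation $\Ot$ hides powers of the logarithms of the numerical parameters in the statement. In Theorems~\ref{thm:warm}--\ref{thm:barrier}, these include no condition number or diameter. We work in real arithmetic. A law $\mu$ is \emph{$M$-warm} for $\pi$ if $\mu\le M\pi$. Given a tolerance $\delta\le1/4$, it is \emph{nearly warm} for $\pi$ if it is within total variation (TV) distance $\delta$ of a $3$-warm law.

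\section{Freezing the Newton-Langevin diffusion}

\subsection{Self-concordance and Newton's method}

Let $\cC\subseteq\R^d$ be open and convex, and let $\alpha\in(0,1]$. A $C^3$ function $U:\cC\to\R$ is \emph{$\alpha$-self-concordant} if $\nabla^2U\succ0$, $U\to\infty$ at $\partial\cC$, and
\[
|\nabla^3U(x)[w,w,w]|\le2\alpha^{-1/2}\,\nabla^2U(x)[w,w]^{3/2}.
\]
The case $\alpha=1$ is standard self-concordance. A \emph{$\nu$-self-concordant barrier} is a $1$-self-concordant $\phi$ with $\langle\nabla\phi,(\nabla^2\phi)^{-1}\nabla\phi\rangle\le\nu$, where $\nu\ge1$. The last condition says that $e^{-\phi/\nu}$ is concave. For $0<\lambda\le1$, adding a linear function to $\lambda\phi$ gives a $\lambda$-self-concordant function.

Put $\|w\|_x^2=\nabla^2U(x)[w,w]/\alpha$ and $\omega(r)=r-\ln(1+r)$. If $r=\|w\|_x<1$, then $x+w\in\cC$ and
\begin{gather}
\nabla^2U(x+w)\preceq(1-r)^{-2}\,\nabla^2U(x),\label{eq:sc1}\\
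\alpha\,\omega(r)\le U(x+w)-U(x)-\langle\nabla U(x),w\rangle\le\alpha\,\omega(-r).\label{eq:sc2}
\end{gather}
The lower bound in~\eqref{eq:sc2} holds whenever $x+w\in\cC$; see~\cite[\S4.1]{Nes04}. We call $x$ \emph{central} for $U$ if the Newton decrement of $U/\alpha$ at $x$ is at most $1/4$. From a central point, Newton's method reduces the decrement to $1/b$ in $O(\log\log b)$ steps.

A \emph{gradient query} at $x\in\R^d$ returns $U(x)$ and $\nabla U(x)$, or reports that $x\notin\cC$. A \emph{Hessian query} also returns $\nabla^2U(x)$.

We say that a procedure has \emph{error $\delta$ and cost $N$} if there is an event of probability at least $1-\delta$ with two properties. On it, the output equals a random variable with the prescribed law. Also, the expectation of the number of gradient queries, restricted to it, is at most $N$. Errors and costs add under composition. If we stop such a procedure after $N/\delta$ gradient queries, we get TV error at most $2\delta$ with at most $2N$ expected queries.

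\subsection{The sampler}

The sampler has two parts. The first is the \emph{frozen metric}. Given points $X_1,\dots,X_n$ and a potential $U$, set
\begin{equation}\label{eq:frozen}
z=\frac1n\sum_{j=1}^nX_j,\qquad A=\frac1n\sum_{j=1}^n[\nabla^2U(X_j)]^{-1}.
\end{equation}
We move the origin to $z$ and choose coordinates in which $A$ is a fixed multiple of the identity.

The second part is a \emph{kinetic process} in these coordinates. Let $W:\R^d\to\R$ be convex and Lipschitz, and let $\nabla W$ be a measurable choice of subgradient. A particle moves with $\dot x=v$, and its velocity jumps in two ways.
\begin{enumerate}
\item \emph{Refreshments.} At rate $1$, the velocity is redrawn from $\gamma=\mathcal N(0,I_d)$.
\item \emph{Bounces.} Let $g=\nabla W(x)+\xi$, where $\xi\sim\mathcal N(0,dI_d)$. A bounce with mark $\xi$ occurs at rate $\langle g,v\rangle_+$ with respect to the law of $\xi$. It replaces the component of $v$ along $g/|g|$ by $-R$, where $R$ is independent with density $re^{-r^2/2}$ on $(0,\infty)$.
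\end{enumerate}
The noise $\xi$ and the random $R$ remove the factor $\sqrt d$ that is lost in the rate for the ordinary bouncy particle sampler~\cite{LW22}. The process commutes with rotations, so the whole construction is affine equivariant.

\section{Convergence analysis}

\subsection{A Brascamp-Lieb inequality from few samples}

We use two inequalities. The Brascamp-Lieb inequality~\cite{BL76} states that for $\pi\propto e^{-U}$ with $\nabla^2U\succ0$ on an open convex set,
\begin{equation}\label{eq:bl}\tag{$\mathsf{BL}$}
\var_\pi f\le\E_\pi\langle\nabla f,(\nabla^2U)^{-1}\nabla f\rangle .
\end{equation}
The KLS theorem~\cite{BKL26,BK26} gives a universal $\CK\ge1$ such that every log-concave $\pi$ with $\cov\pi\preceq I_d$ satisfies
\begin{equation}\label{eq:kls}\tag{$\mathsf{KLS}$}
\var_\pi f\le\CK\,\E_\pi|\nabla f|^2 .
\end{equation}

For linear $f$, \eqref{eq:bl} gives $\cov\pi\preceq\E_\pi(\nabla^2U)^{-1}$. This does not suffice for us, because the expectation could be carried by rare, very large eigenvalues that a few samples would miss. The next theorem shows that the inequality survives truncation at the scale of the covariance.

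\begin{thm}\label{thm:freeze}
Let $U$ be $C^2$ with $\nabla^2U\succ0$ on an open convex set, and let $\pi\propto e^{-U}$ have covariance $\Sigma$. Put $\kappa=2+\CK$. Then
\begin{equation}\label{eq:trunc}
\E_\pi\big[(\nabla^2U+\Sigma^{-1})^{-1}\big]\succeq\Sigma/\kappa .
\end{equation}
Let $X_1,\dots,X_n$ be independent draws from $\pi$, with $n\ge8\kappa\ln(d/\delta)$. With probability at least $1-\delta$, the matrix $A$ in~\eqref{eq:frozen} satisfies $A\succeq\Sigma/(2\kappa)$, and hence
\[
\var_\pi f\le2\kappa\CK\,\E_\pi\langle\nabla f,A\nabla f\rangle\qquad\text{for all locally Lipschitz }f\in L^2(\pi).
\]
\end{thm}

\begin{proof}
We may assume $\Sigma=I_d$. As in the analysis of the proximal sampler~\cite{CCSW22}, let $Y=X+Z$ with $X\sim\pi$ and $Z\sim\gamma$ independent. Let $m(y)$ and $\Sigma_y$ be the mean and covariance of $X$ given $Y=y$. The conditional potential has Hessian $\nabla^2U+I_d$, so~\eqref{eq:bl} gives
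\begin{equation}\label{eq:cond}
\Sigma_Y\preceq\E\big[(\nabla^2U(X)+I_d)^{-1}\bigm|Y\big]\preceq I_d .
\end{equation}
The Jacobian of $m$ is $\Sigma_y$. As a sum of independent vectors, $Y$ has Poincar\'e constant at most $\CK+1$. For a unit vector $u$, we therefore have
\[
1=\E\langle u,\Sigma_Yu\rangle+\var\langle u,m(Y)\rangle
\le\E\langle u,\Sigma_Yu\rangle+(\CK+1)\,\E|\Sigma_Yu|^2\le\kappa\,\E\langle u,\Sigma_Yu\rangle .
\]
Together with~\eqref{eq:cond}, this proves~\eqref{eq:trunc}.

We now use the matrix Chernoff bound~\cite{Tro12}. If $0\preceq T_j\preceq I_d$ are i.i.d.\ with $\E T_j\succeq I_d/\kappa$, then $\frac1n\sum_jT_j\succeq I_d/(2\kappa)$ except with probability $de^{-n/(8\kappa)}$. Apply it to $T_j=(\nabla^2U(X_j)+I_d)^{-1}\preceq[\nabla^2U(X_j)]^{-1}$. The last claim follows from~\eqref{eq:kls}.
\end{proof}

\subsection{Convergence of the kinetic process}

\begin{thm}\label{thm:kinetic}
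Let $W$ be convex and Lipschitz, and suppose that $\pi\propto e^{-W}$ has Poincar\'e constant at most $1$. Then $\pi\otimes\gamma$ is invariant for the kinetic process. If $(x_0,v_0)\sim\mu_0\otimes\gamma$, the law $\mu_t$ of $x_t$ satisfies
\[
\chi^2(\mu_t\,\|\,\pi)\le2e^{-ct/\ln d}\,\chi^2(\mu_0\,\|\,\pi).
\]
\end{thm}

The proof is in Appendix~\ref{app:kinetic}. The rate does not involve the Lipschitz constant. The work per unit time is the number of bounces, which is at most $d+\E_\pi|\nabla W|$ at stationarity.

A self-concordant potential need not be Lipschitz. In Appendix~\ref{app:implement} we replace it by a Lipschitz surrogate, simulate the bounces by thinning, and obtain the following.

\begin{prop}\label{prop:implement}
Let $U$ be $\alpha$-self-concordant and $\pi\propto e^{-U}$. Suppose that $\cov\pi\preceq c_0I_d$, where $c_0=1/(256\,\CK)$. Suppose also that $U\le\inf U+D$ on the ball $\{|x|\le\rho\}$, where $D\ge d$ and $\rho\le1$ are known. Given one draw from an $M$-warm law, we can output a draw from $\pi$ with error $O(M\delta)$ and cost $\Ot(MD/\rho)$. The parameters $\alpha$ and $\delta$ enter the cost only through logarithms.
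\end{prop}

\subsection{One step of the algorithm}

The frozen metric must meet both hypotheses of Proposition~\ref{prop:implement}. Theorem~\ref{thm:freeze} shows that it is large enough, and self-concordance shows that it is not too large. From now on, $n=\lceil8\kappa\ln(d/\delta)\rceil$.

\begin{prop}\label{prop:step}
Let $U'$ and $U$ have the same domain and be $\alpha'$- and $\alpha$-self-concordant, with $\nabla^2U\preceq\nabla^2U'$. Suppose that $\pi'\propto e^{-U'}$ is nearly warm for $\pi\propto e^{-U}$. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent, where $X_j\sim\pi'$ and each $Y_i$ has a law that is nearly warm for $\pi$. With $n$ Hessian queries, we can output $n$ independent draws from $\pi$, independent of $(X_1,\dots,X_n)$, with error $O(n\delta)$ and cost $\Ot(d/\sqrt{\alpha'})$.
\end{prop}

\begin{proof}
Form $z$ and $A$ from $U'$ and the $X_j$ as in~\eqref{eq:frozen}. By Theorem~\ref{thm:freeze} and Lemma~\ref{lem:cov} in Appendix~\ref{app:aux}, except with probability $\delta$,
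\begin{equation}\label{eq:dom}
\cov\pi\preceq24^2\cov\pi'\preceq c_0C_0A,\qquad C_0:=2\cdot24^2\kappa/c_0 .
\end{equation}
By Lemma~\ref{lem:level} and near warmness, except with probability $4n\delta$,
\begin{equation}\label{eq:low}
U(X_j)-\inf U\le2d+2\ln(1/\delta)\qquad\text{for all }j .
\end{equation}

Let $w$ satisfy $\langle w,A^{-1}w\rangle\le\alpha'/(4n)$. Write $H_j=\nabla^2U'(X_j)$ and $w_j=H_j^{-1}A^{-1}w$. Then
\[
\frac1n\sum_jw_j=w,\qquad\frac1n\sum_j\langle w_j,H_jw_j\rangle=\langle w,A^{-1}w\rangle .
\]
Hence $\langle w_j,H_jw_j\rangle\le\alpha'/4$ for every $j$. By~\eqref{eq:sc1}, the segment from $X_j-w_j$ to $X_j+w_j$ lies in the domain, and $\nabla^2U\preceq\nabla^2U'\preceq4H_j$ on it. Thus
\[
U(X_j+w_j)+U(X_j-w_j)\le2U(X_j)+1 .
\]
We bound $U(X_j-w_j)$ below by $\inf U$ and use convexity and~\eqref{eq:low}:
\[
U(z+w)-\inf U\le\frac1n\sum_j\big(U(X_j+w_j)-\inf U\big)\le4d+4\ln(1/\delta)+1=:D .
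\]

In the coordinates $x=z+(C_0A)^{1/2}\tilde x$, Proposition~\ref{prop:implement} therefore applies with this $D$ and $\rho=\sqrt{\alpha'/(4C_0n)}$. Condition on the $X_j$ and run it independently from each $Y_i$. Replacing the law of $Y_i$ by a $3$-warm law adds error $\delta$. The prescribed conditional law of the outputs is $\pi^{\otimes n}$ whatever the $X_j$ are, which gives the independence.
\end{proof}

Applying Proposition~\ref{prop:step} twice moves an ensemble of $2n$ independent draws from $\pi'$ to $\pi$. First we update the second half, using the metric of the first half. Then we update the first half, using the metric of the new second half, with $U'=U$. We call this an \emph{ensemble step}. It takes $2n$ Hessians and has cost $\Ot(d/\sqrt{\min(\alpha,\alpha')})$.

\section{Applications}

\subsection{Self-concordant potentials}

The first application is an algorithmic counterpart of the universal rate of~\eqref{eq:nld}.

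\begin{thm}\label{thm:warm}
Let $V$ be $1$-self-concordant, let $\pi\propto e^{-V}$, and let $\mu$ be $M$-warm for $\pi$, with $M$ a constant. We can sample within TV distance $\varepsilon$ of $\pi$ using $O(\log(d/\varepsilon))$ independent draws from $\mu$, as many Hessian queries, and $\Ot(d)$ expected gradient queries.
\end{thm}

\begin{proof}
We first check that~\eqref{eq:trunc} holds under $\mu$ with a constant depending on $M$. Take $\Sigma=I_d$, fix a unit vector $u$, and let $F=\langle u,p\rangle\in(0,1]$, where $p=(\nabla^2V+I_d)^{-1}u$. By self-concordance,
\[
|\langle\nabla F,w\rangle|=|\nabla^3V[w,p,p]|\le2\|w\|_x\,\nabla^2V[p,p]\le2\|w\|_x\,F .
\]
So $\var_\pi\ln F\le4$ by~\eqref{eq:bl}. From~\eqref{eq:trunc} and $F\le1$ we get $\pi\{F\ge1/(2\kappa)\}\ge1/(2\kappa)$. Chebyshev's inequality then gives $\E_\pi\ln F\ge-\ln(2\kappa)-\sqrt{8\kappa}$. Warmness gives $\E_\mu\ln F\ge\E_\pi\ln F-2\sqrt M$. By Jensen's inequality, $\E_\mu F$ is bounded below in terms of $M$ alone.

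The matrix Chernoff bound now gives~\eqref{eq:dom} for draws from $\mu$, once $n$ and $C_0$ are multiplied by constants depending on $M$. Also,~\eqref{eq:low} fails with probability at most $Mn\delta$. The rest of the proof of Proposition~\ref{prop:step} applies with $U'=U=V$ and one further draw from $\mu$ as the starting point. Take $\delta$ to be a large constant power of $\varepsilon/d$.
\end{proof}

Without a warm start, we lower the inverse temperature gradually. Consider a family $\pi_\lambda\propto e^{-f-\lambda\psi}$ with log-normalizer $\Lambda$, so that $\Lambda''(\lambda)=\var_{\pi_\lambda}\psi$. Let $\lambda'=\lambda-\Delta$ and $q=\lceil\log_2(2/\delta)\rceil$. By Taylor's formula,
\begin{align}
\ln\E_{\pi_\lambda}\Big(\frac{\D\pi_\lambda}{\D\pi_{\lambda'}}\Big)^q
&=\Lambda(\lambda+q\Delta)-(q+1)\Lambda(\lambda)+q\Lambda(\lambda')\notag\\
&=\int_\lambda^{\lambda+q\Delta}(\lambda+q\Delta-s)\,\Lambda''(s)\,\D s+q\int_{\lambda'}^\lambda(s-\lambda')\,\Lambda''(s)\,\D s .\label{eq:cool}
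\end{align}
If this is at most $1/2$, then by Markov's inequality the density ratio exceeds $2$ with $\pi_\lambda$-probability at most $\delta$. Conditioning on the complementary event shows that $\pi_\lambda$ is nearly warm for $\pi_{\lambda'}$.

\begin{thm}\label{thm:cold}
Let $V$ be $\alpha$-self-concordant and $\pi\propto e^{-V}$. Given a central point for $V$, we can sample within TV distance $\varepsilon$ of $\pi$ using $\Ot(\sqrt d)$ Hessian queries and $\Ot(d^{3/2}/\sqrt\alpha)$ expected gradient queries.
\end{thm}

\begin{proof}
Let $\pi_\lambda\propto e^{-\lambda V}$ for $\lambda\ge1$. Each $\lambda V$ is $\alpha$-self-concordant. By Lemma~\ref{lem:init}, there is a $\lambda_0$, polynomial in $d$, $1/\alpha$ and $1/\delta$, for which a few Newton steps give a Gaussian within TV distance $O(\delta)$ of $\pi_{\lambda_0}$. Draw $2n$ points from this Gaussian.

The potential of a log-concave measure has variance at most $d$~\cite{FMW16}, so $\Lambda''(s)\le d/s^2$. If $\Delta\le\lambda/(3q\sqrt d)$, then $\lambda'\ge\lambda/2$ and~\eqref{eq:cool} is at most
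\[
\frac{d\Delta^2}{\lambda^2}\Big(\frac{q^2}2+2q\Big)\le\frac12 .
\]
So $O(q\sqrt d\ln\lambda_0)$ ensemble steps lead from $\lambda_0$ to $1$, each at cost $\Ot(d/\sqrt\alpha)$. Take $\delta$ to be a large constant power of $\varepsilon\alpha/d$, so that the total error is at most $\varepsilon/2$.
\end{proof}

\subsection{Sampling from a convex set with a barrier}

\begin{thm}\label{thm:barrier}
Let $\phi$ be a $\nu$-self-concordant barrier for an open convex set $\cC\subseteq\R^d$. Let $\theta\in\R^d$ be such that $\pi\propto e^{-\langle\theta,\cdot\rangle}\mathbf 1_\cC$ is a probability measure. Given a central point for $\phi+\langle\theta,\cdot\rangle$, we can sample within TV distance $\varepsilon$ of $\pi$ using
\[
\Ot(\sqrt{\nu+d})\ \text{Hessian queries}\qquad\text{and}\qquad\Ot(d\sqrt{\nu+d})\ \text{expected gradient queries}
\]
to $\phi$. The hidden factors are powers of $\ln(d\nu/\varepsilon)$.
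\end{thm}

\begin{proof}
Let $\pi_\lambda\propto e^{-\langle\theta,\cdot\rangle-\lambda\phi}$ on $\cC$, so that $\pi_0=\pi$. The concave function $e^{-\phi/\nu}$ grows at most linearly, and $\pi$ has exponential tails. Hence $\Lambda$ is finite and continuous on $[0,\infty)$ and smooth on $(0,\infty)$. By~\eqref{eq:bl} and the barrier condition,
\begin{equation}\label{eq:varphi}
\Lambda''(\lambda)=\var_{\pi_\lambda}\phi\le\nu/\lambda .
\end{equation}

The proof of Theorem~\ref{thm:cold}, applied to $V=\phi+\langle\theta,\cdot\rangle$, produces $2n$ independent draws from $\pi_1$. It takes $\Ot(\sqrt d)$ Hessians and has cost $\Ot(d^{3/2})$. We then follow the schedule
\[
N=\lceil4q\sqrt\nu\rceil,\qquad\lambda_k=(k/N)^2\quad(k=N,\dots,1),\qquad\lambda_0=(\delta/N)^2 .
\]
A step from $\lambda=\lambda_k$ to $\lambda'=\lambda_{k-1}$ has $\Delta\le2\sqrt\lambda/N$. We use~\eqref{eq:varphi}, together with $(s-\lambda')/s\le\Delta/\lambda$ on $[\lambda',\lambda]$, to bound~\eqref{eq:cool} by
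\[
\frac{\nu\Delta^2}\lambda\Big(\frac{q^2}2+q\Big)\le\frac{6q^2\nu}{N^2}\le\frac12 .
\]
So each distribution is nearly warm for the next.

The potential of $\pi_{\lambda_k}$ is $\lambda_k$-self-concordant. For $k\ge2$, the ensemble step from $\lambda_k$ to $\lambda_{k-1}$ therefore costs $\Ot(d/\sqrt{\lambda_{k-1}})=\Ot(dN/k)$. For the last step we apply Proposition~\ref{prop:step} only once, with $\alpha'=\lambda_1$, at cost $\Ot(dN)$. The small parameter $\lambda_0$ enters only through logarithms. Summing the harmonic series, the schedule costs $\Ot(d\sqrt\nu)$ and takes $O(nN)$ Hessians.

Finally, as in~\cite{CLLMRS20}, the remaining barrier term is negligible. By~\eqref{eq:varphi},
\[
D_{\rm KL}(\pi_{\lambda_0}\,\|\,\pi)=\int_0^{\lambda_0}s\,\Lambda''(s)\,\D s\le\nu\lambda_0\le\delta^2 .
\]
We conclude by Pinsker's inequality, taking $\delta$ to be a large constant power of $\varepsilon/(d\nu)$.
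\end{proof}

The case $\theta=0$ is uniform sampling, started near the analytic center. In general, the required point lies near the central path, and the classical path-following method finds it. A log-concave density $e^{-f}$ is a marginal of $e^{-t}$ on the epigraph $\{(x,t):f(x)<t\}$. So Theorem~\ref{thm:barrier} covers every log-concave target whose epigraph comes with a self-concordant barrier. Besides the queries, the algorithm performs $O(d^3)$ arithmetic operations per Hessian and $O(d^2)$ per gradient.

\section{Open questions}\label{sec:open}

We do not know whether the factor $d$ in Theorem~\ref{thm:barrier} is necessary. Without Hessian queries, order $d$ gradients are needed even for Gaussian targets~\cite{CDLLN24}. With them, a bound of $\Ot(\sqrt{\nu+d})$ queries in total would complete the analogy with optimization. A more modest goal is to remove the factor $\sqrt d$ between Theorems~\ref{thm:warm} and~\ref{thm:cold}.

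It also remains to treat convex bodies given only by a separation oracle. Every convex body has a $d$-self-concordant barrier~\cite{Che23}, but evaluating it is expensive. We use the Hessian of the barrier to certify that an ellipsoid fits inside the body. Is there a cheap substitute for this certificate?

\appendix

\section{Proof of the convergence of the kinetic process}\label{app:kinetic}

We prove Theorem~\ref{thm:kinetic}. Let $\Pi=\pi\otimes\gamma$. Norms and inner products of functions are those of $L^2(\Pi)$, and $\E$ also averages over an independent mark $\xi$. Let $J_x(v,\D v')$ be the jump kernel, including the rates, and let $r(x,v)$ be its total mass. This kernel has a Lebesgue density.

The rate $r$ grows at most linearly in $|v|$. Each jump increases $|v|^2$ by at most a freshly drawn variable of bounded mean. So the process does not explode.

\subsection{Time reversal and dissipation}

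Given $(x,\xi)$, write $v=ae+v^\perp$ with $e=g/|g|$. Let $\mathsf r_\pm$ be the laws of $\pm R$. If $\gamma_1$ is the standard Gaussian on $\R$, then $a_+\gamma_1(\D a)=\mathsf r_+(\D a)/\sqrt{2\pi}$. The bounce part of $\gamma(\D v)J_x(v,\D v')$ is therefore
\begin{equation}\label{eq:flux}
\frac1{\sqrt{2\pi}}\,\E_\xi\big[|g|\,\gamma(\D v^\perp)\,\mathsf r_+(\D a)\,\mathsf r_-(\D a')\big],\qquad v'=a'e+v^\perp .
\end{equation}
It follows that $\gamma(\D v)J_x(v,\D v')$ is invariant under $(v,v')\mapsto(-v',-v)$. Moreover,
\[
r(x,v)-r(x,-v)=\E_\xi\langle g,v\rangle=\langle\nabla W(x),v\rangle .
\]

Start the process from $\Pi$. A path on $[0,t]$ with jump times $t_1<\dots<t_k$ and successive velocities $v^0,\dots,v^k$ has density proportional to
\[
e^{-W(x_0)}\,\gamma(v^0)\prod_{i=1}^kJ_{x_{t_i}}(v^{i-1},v^i)\,\exp\Big(-\int_0^tr(x_s,v_s)\,\D s\Big).
\]
The two identities above show that this density is unchanged when we reverse time and flip the velocities. For fixed times and velocities, $x_0\mapsto x_t$ is a translation, so there is no Jacobian. Hence $\Pi$ is invariant. The semigroup $P_t$ is a strongly continuous contraction semigroup on $L^2(\Pi)$, and $P_t^*=\mathsf FP_t\mathsf F$, where $\mathsf F$ flips the velocity.

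Define the dissipation
\[
\cD(f)=\frac12\int\big(f(x,v')-f(x,v)\big)^2\,J_x(v,\D v')\,\Pi(\D x,\D v),
\]
and note that $\cD(\mathsf Ff)=\cD(f)$. For bounded $f$, the process $s\mapsto(P_{t-s}f)(x_s,v_s)$ is a martingale. It is continuous between jumps, as one sees by conditioning on the first jump. Its variance is at least the expected sum of its squared jumps. Using the flip symmetry, we get
\begin{equation}\label{eq:diss}
\|f\|^2-\|P_t^*f\|^2\ge2\int_0^t\cD(P_s^*f)\,\D s .
\end{equation}
By Fatou's lemma, this extends to all $f\in L^2(\Pi)$.

Let $h(x)=\int f(x,v)\,\gamma(\D v)$ and $f^\perp=f-h$. The refreshments contribute $\|f^\perp\|^2$ to $\cD(f)$. To compute the contribution of the bounces, let $\bar f(x,\xi,v^\perp)$ be the average of $f$ over $a\sim\mathsf r_-$. Then~\eqref{eq:flux} gives
\begin{equation}\label{eq:D}
\cD(f)=\|f^\perp\|^2+\tfrac12\,\E\big[|g|\,|a|\,(f-\bar f)^2\big].
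\end{equation}

\subsection{The modified norm}

Let $f$ have mean zero. Let $L=\Delta-\langle\nabla W,\nabla\cdot\rangle$ and $u=(1-L)^{-1}h$. The spectral gap of $-L$ is at least $1$, so the spectral theorem gives
\begin{equation}\label{eq:spec}
\langle h,Lu\rangle\le-\tfrac12\|h\|^2,\qquad\|Lu\|\le\|h\|,\qquad\|\nabla u\|\le\tfrac12\|h\| .
\end{equation}
The drift of $L$ is bounded, so cutoff and mollification show that $C_c^\infty$ is a core for $L$. Since $W$ is convex, Bochner's identity gives $\|\nabla^2u\|\le\|Lu\|$, in Frobenius norm. Consequently
\[
\|\langle\nabla W,\nabla u\rangle\|\le\|Lu\|+\|\Delta u\|\le2\sqrt d\,\|h\|,
\qquad\text{and so}\qquad\E\langle g,\nabla u\rangle^2\le5d\,\|h\|^2 .
\]
Given $x$, the variable $Y=\langle g,\nabla u\rangle$ is Gaussian, so $\E_\xi Y^4\le3(\E_\xi Y^2)^2$. Also $\E_\xi|g|^{-2}\le\E|\xi|^{-2}=1/(d(d-2))\le3/d^2$. By the Cauchy-Schwarz inequality,
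\begin{equation}\label{eq:g}
\E Y^2\le5d\,\|h\|^2,\qquad\E\big[Y^2/|g|\big]\le15\,\|h\|^2 .
\end{equation}

Define the bounded operator $\mathsf Af=\langle v,\nabla u\rangle$, and let $j(x)=\int vf(x,v)\,\gamma(\D v)$. Then $\|j\|\le\|f^\perp\|$, and
\begin{equation}\label{eq:equiv}
|\langle f,\mathsf Af\rangle|=|\langle j,\nabla u\rangle|\le\tfrac12\|h\|\,\|f^\perp\|\le\tfrac14\|f\|^2 .
\end{equation}
Let $\cG$ be the generator of $P_t$. For $u\in C_c^\infty$, Dynkin's formula gives
\begin{equation}\label{eq:gen}
\cG\langle v,\nabla u\rangle=Lu+\big(\nabla^2u[v,v]-\Delta u\big)-\E_\xi\big[k(a)\,Y\big]-\langle v,\nabla u\rangle ,
\end{equation}
where $k(a)=a_+(a+\sqrt{\pi/2})-1$. Since $\cG$ is closed, the bounds above extend~\eqref{eq:gen} to $u=(1-L)^{-1}h$.

The function $k$ has mean zero under $\gamma_1$. With $p=\gamma_1([-1/d,1/d])$, write $k=k_1+k_2$, where
\[
k_1(a)=a_+\big(a+\sqrt{\pi/2}\big)-\frac{\mathbf 1_{|a|>1/d}}{1-p},\qquad k_2(a)=\frac{\mathbf 1_{|a|>1/d}}{1-p}-1 .
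\]
Both have mean zero, and $\E[k_1^2/|a|]\le C\ln d$ and $\E k_2^2\le2/d$. Given $(x,\xi)$, the variable $a$ is standard Gaussian and independent of $v^\perp$. We may therefore subtract $\bar f$ from $f$ in the term with $k_1$, and subtract $h$ in the term with $k_2$. By~\eqref{eq:D} and~\eqref{eq:g},
\begin{align*}
|\E[f\,k(a)\,Y]|&\le|\E[(f-\bar f)\,k_1Y]|+|\E[f^\perp k_2Y]|\\
&\le\sqrt{2\cD(f)}\,\sqrt{15C\ln d}\,\|h\|+\sqrt{10}\,\|f^\perp\|\,\|h\| .
\end{align*}
The second term of~\eqref{eq:gen} has mean zero in $v$ and norm at most $\sqrt2\,\|h\|$. Combining these estimates with~\eqref{eq:spec} and~\eqref{eq:equiv},
\begin{equation}\label{eq:first}
\langle f,\cG\mathsf Af\rangle\le-\tfrac12\|h\|^2+C\sqrt{\ln d\;\cD(f)}\,\|h\| .
\end{equation}

Next, $\mathsf A^*f$ is the function $w\in H^1(\pi)$ that satisfies $\langle w,\psi\rangle+\langle\nabla w,\nabla\psi\rangle=\langle j,\nabla\psi\rangle$ for all $\psi\in H^1(\pi)$. Taking $\psi=w$ gives $\|\nabla w\|\le\|j\|$. Since $\cG w=\langle v,\nabla w\rangle$,
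\begin{equation}\label{eq:second}
\langle f,\cG\mathsf A^*f\rangle=\langle j,\nabla w\rangle\le\|f^\perp\|^2\le\cD(f).
\end{equation}

Now let $f_t=P_t^*f_0$, where $f_0$ has mean zero and lies in the domain of $\cG^*$. Adding~\eqref{eq:first} and~\eqref{eq:second} gives, for a universal $C_1\ge1$ and almost every $t$,
\[
\partial_t\langle f_t,\mathsf Af_t\rangle\le-\tfrac14\|h_t\|^2+C_1\ln d\;\cD(f_t).
\]
Put $\tau=1/(2C_1\ln d)$ and $\mathcal L(f)=\frac12\|f\|^2+\tau\langle f,\mathsf Af\rangle$. By~\eqref{eq:equiv}, $\frac38\|f\|^2\le\mathcal L(f)\le\frac58\|f\|^2$. By~\eqref{eq:diss},
\[
\partial_t\mathcal L(f_t)\le-\tfrac12\cD(f_t)-\tfrac\tau4\|h_t\|^2\le-\tfrac\tau4\|f_t\|^2 .
\]
Gr\"onwall's inequality gives $\|f_t\|^2\le2e^{-ct/\ln d}\|f_0\|^2$. By density, this holds for every $f_0$ of mean zero. We take $f_0=\D\mu_0/\D\pi-1$ and pass to the law of the position. \qed

\section{Implementation}\label{app:implement}

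We prove Proposition~\ref{prop:implement}. Normalize $U(0)=0$. Then $\inf U\ge-D$, and $U\le D$ on the ball of radius $\rho$. In this appendix, ``polynomial'' and ``polylogarithmic'' refer to $D$, $1/\rho$, $1/\alpha$, $M$ and $1/\delta$.

\subsection{A Lipschitz surrogate}

We extend $U$ linearly along rays once its tangent planes become too steep. Put
\[
I(y)=\langle\nabla U(y),y\rangle-U(y),\qquad Q=2D/\delta,\qquad\Omega=\{y\in\cC:I(y)\le Q\} .
\]
We have $I(0)=0$. Along each ray from the origin, $I$ increases, and it tends to infinity at $\partial\cC$. Let $p(x)$ be the last point of $\Omega$ on the segment $[0,x]$, and define
\[
W(x)=\sup_{y\in\Omega}\{\langle\nabla U(y),x\rangle-I(y)\}.
\]
Then $W$ is convex, $W\le U$, and $W=U$ on $\Omega$. If $x\notin\Omega$, write $x=tp$ with $p=p(x)$ and $t>1$. For every $y\in\Omega$,
\[
\langle\nabla U(y),x\rangle-I(y)=t\big(\langle\nabla U(y),p\rangle-I(y)\big)+(t-1)I(y)\le tU(p)+(t-1)Q ,
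\]
with equality at $y=p$. So $W(x)=tU(p)+(t-1)Q$, and we may take $\nabla W(x)=\nabla U(p(x))$ for all $x$. Since $Q>D$, this formula also shows that $W\ge\inf U$ and that $W$ is coercive. Let $\widetilde\pi\propto e^{-W}$.

Comparing a tangent plane with the values on the ball of radius $\rho$ gives
\begin{equation}\label{eq:grad}
\rho\,|\nabla U(y)|\le D+I(y),\qquad\rho\,|\nabla W(x)|\le D+\langle\nabla W(x),x\rangle .
\end{equation}
By the first bound, $W$ is $G$-Lipschitz with $G=(Q+D)/\rho$. The right side of the second bound is nonnegative, and it equals $D+W(x)+Q\ge Q$ outside $\Omega$. Integration by parts shows that its mean under $\widetilde\pi$ is $D+d\le2D$. Hence
\begin{equation}\label{eq:virial}
\E_{\widetilde\pi}|\nabla W|\le2D/\rho,\qquad\widetilde\pi(\Omega^c)\le\delta .
\end{equation}
It follows that $\pi\le\widetilde\pi/(1-\delta)$ and $\|\pi-\widetilde\pi\|_{\rm TV}\le\delta$. By Lemma~\ref{lem:cov} with $M=2$ and by~\eqref{eq:kls}, the Poincar\'e constant of $\widetilde\pi$ is at most $1$. The starting law is $2M$-warm for $\widetilde\pi$. By Theorem~\ref{thm:kinetic}, the position at time $T=C\ln d\,\ln(M/\delta)$ is within TV distance $2\delta$ of $\pi$.

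It remains to evaluate $\nabla W$. For $y\in\Omega$ and $|w|\le\rho$, inequality~\eqref{eq:sc2} gives
\[
\alpha\,\omega(\|w-y\|_y)\le U(w)+I(y)-\langle\nabla U(y),w\rangle\le2(Q+D).
\]
Since $\omega(r)\ge r/2-1$, we get $\|w-y\|_y\le B:=4(Q+D)/\alpha+2$. Applying this to $\pm w$ gives $\|w\|_y\le B$. Thus $\nabla^2U\preceq(B/\rho)^2I_d$ on $\Omega$.

One gradient query tests membership in $\Omega$. Bisection on $[0,x]$ therefore finds $y\in[0,p(x)]$ within distance $\eta\rho^2/B^2$ of $p(x)$. The vector $\widehat g(x)=\nabla U(y)$ satisfies
\[
|\widehat g(x)-\nabla W(x)|\le\eta,\qquad|\widehat g(x)|\le G ,
\]
and computing it takes $O(\ln(2+|x|B/(\eta\rho)))$ queries. We take $\eta=\delta/(T\sqrt d\,(G+d))\le1/4$.

\subsection{Simulating the bounces}

We simulate exactly the process in which $\widehat g$ replaces $\nabla W$. Consider a flight from $(x,v)$, and put
\[
s(t)=\langle\nabla W(x+tv),v\rangle/|v|,\qquad\widehat s(t)=\langle\widehat g(x+tv),v\rangle/|v|,\qquad0\le t\le T .
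\]
By convexity $s$ is nondecreasing, and $|\widehat s-s|\le1/4$. Let $m=\lceil\log_2G\rceil$ and $\ell=1/(4Gm|v|)$. For each $0\le i<m$, run bisection on $[0,T]$ with the test $\widehat s(t)\le2^i$, down to precision $\ell$. This gives a time $t_i$ such that
\[
\widehat s(t)\le2^{i+1}\ \text{ for }t<t_i,\qquad s(t)\ge2^{i-1}\ \text{ for }t_i+\ell<t\le T .
\]
Set $t_m=\infty$ and $\bar s(t)=\min\{2^{i+1}:t<t_i\}$. Then $\widehat s\le\bar s\le4G$. Moreover, $\bar s\le2+8s_+$ outside the $m$ intervals $[t_i,t_i+\ell]$.

We generate candidates $(t,\xi)$ from a Poisson process with intensity $\bar s(t)|v|+|\langle\xi,v\rangle|$, with respect to $\D t$ times the law of $\xi$. At each candidate we evaluate $\widehat g$, and we accept with probability
\[
\frac{\langle\widehat g(x+tv)+\xi,v\rangle_+}{\bar s(t)|v|+|\langle\xi,v\rangle|}\le1 .
\]
The flight ends at the first accepted candidate, at the next refreshment, or when the total time reaches $T$.

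\subsection{Error and cost}

The path law from our start is at most $2M$ times the stationary path law. So we compute at stationarity and multiply by $2M$.

Differentiating the density of $\xi$ shows that the jump kernels for $\widehat g$ and $\nabla W$ differ by a signed measure of total variation at most
\[
|v|\,\frac\eta d\,\E\big[(G+|\xi|)\,|\xi|\big]\le|v|\,(G+d)\,\eta .
\]
The two processes can thus be coupled to agree up to time $T$, except with probability $T\sqrt d\,(G+d)\,\eta=\delta$.

By~\eqref{eq:virial}, the expected number of flights is at most $1+T(1+d+2D/\rho)=\Ot(D/\rho)$. The exceptional intervals contribute at most one expected candidate per flight. The expected number of other candidates is at most
\[
T\,\E\big[8\langle\nabla W,v\rangle_++(2+\sqrt d)\,|v|\big]=\Ot(D/\rho).
\]

Each candidate and each majorant $\bar s$ takes polylogarithmically many queries, provided that $|x|$ and $|v|$ stay polynomially bounded. This fails with probability $O(M\delta)$, by Markov's inequality and the following two facts. First, $\E\sup_{t\le T}|v_t|^2$ is polynomial, because the expected number of jumps is. Second, $\E_\pi|X|\le5D$.

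To see the second fact, let $\zeta=1/(2D)$. Convexity gives $U((1-\zeta)x)\le U(x)+\zeta D$. So for $X\sim\pi$, the law of $(1-\zeta)X$ is $4$-warm for $\pi$. Its mean therefore lies within distance $2$ of $\E X$, since $\cov\pi\preceq I_d$. Hence $|\E X|\le4D$ and $\E|X|\le4D+\sqrt d$. \qed

\section{Auxiliary results}\label{app:aux}

The following facts are standard, and we include their short proofs.

\begin{lem}\label{lem:cov}
Let $\pi$ be log-concave, and let $\mu$ be within TV distance $1/4$ of an $M$-warm law for $\pi$. Then $\cov\pi\preceq(8M)^2\cov\mu$.
\end{lem}

\begin{proof}
Fix a direction, and let $\sigma_\mu$ and $\sigma_\pi$ be the standard deviations along it. By Chebyshev's inequality, some slab of width $4\sigma_\mu$ has $\mu$-measure at least $3/4$. Its $\pi$-measure is then at least $1/(2M)$. A one-dimensional log-concave density is at most $1/\sigma_\pi$~\cite[Lemma 5.5]{LV07}. Hence $4\sigma_\mu/\sigma_\pi\ge1/(2M)$.
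\end{proof}

\begin{lem}\label{lem:level}
If $U$ is convex, attains its infimum, and $\pi\propto e^{-U}$, then $\pi\{U>\inf U+2d+2\ln(1/\delta)\}\le\delta$.
\end{lem}

\begin{proof}
Assume $\inf U=U(0)=0$. Then $U(x/2)\le U(x)/2$, so $\E_\pi e^{U/2}\le2^d$. Apply Markov's inequality.
\end{proof}

\begin{lem}\label{lem:init}
Let $V$ be $\alpha$-self-concordant with $e^{-V}$ integrable. Put $r^2=8d+8\ln(1/\delta)$, $b=r^6/\delta^2$ and $U=bV/\alpha$. Suppose that the Newton decrement of $V/\alpha$ at $x_0$ is at most $1/b$. Then $\mathcal N(x_0,[\nabla^2U(x_0)]^{-1})$ is within TV distance $O(\delta)$ of the law proportional to $e^{-U}$.
\end{lem}

\begin{proof}
Choose coordinates with $x_0=0$ and $\nabla^2U(0)=I_d$. Then $|\nabla U(0)|\le b^{-1/2}$. By~\eqref{eq:sc2}, for $|y|\le r$,
\[
\big|U(y)-U(0)-|y|^2/2\big|\le(r+r^3)/\sqrt b\le2\delta .
\]
So $U-U(0)>r^2/4$ on the sphere of radius $r$, and by convexity also outside it. By Lemma~\ref{lem:level}, both laws give the ball of radius $r$ mass at least $1-\delta$. On this ball, their densities are proportional up to a factor $e^{\pm2\delta}$.
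\end{proof}

\begin{thebibliography}{CLLMRS20}
\small
\bibitem[AC21]{AC21} K.~Ahn and S.~Chewi. Efficient constrained sampling via the mirror-Langevin algorithm. \emph{NeurIPS}, 2021.
\bibitem[BK26]{BK26} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.
\bibitem[BKL26]{BKL26} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan-Lov\'asz-Simonovits conjecture. arXiv:2610.05474, 2026.
\bibitem[BVD18]{BVD18} A.~Bouchard-C\^ot\'e, S.~Vollmer and A.~Doucet. The bouncy particle sampler. \emph{J. Amer. Statist. Assoc.}, 2018.
\bibitem[BL76]{BL76} H.~Brascamp and E.~Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems. \emph{J. Funct. Anal.}, 1976.
\bibitem[CLW23]{CLW23} Y.~Cao, J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.}, 2023.
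\bibitem[CCSW22]{CCSW22} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{COLT}, 2022.
\bibitem[CK26]{CK26} Y.~Chen and Y.~Kook. On two proofs of $d^2$ mixing of weighted Dikin walks. arXiv:2608.28566, 2026.
\bibitem[Che23]{Che23} S.~Chewi. The entropic barrier is $n$-self-concordant. In \emph{Geometric Aspects of Functional Analysis}, 2023.
\bibitem[CDLLN24]{CDLLN24} S.~Chewi, J.~de Dios Pont, J.~Li, C.~Lu and S.~Narayanan. Query lower bounds for log-concave sampling. \emph{J. ACM}, 2024.
\bibitem[CLLMRS20]{CLLMRS20} S.~Chewi, T.~Le Gouic, C.~Lu, T.~Maunu, P.~Rigollet and A.~Stromme. Exponential ergodicity of mirror-Langevin diffusions. \emph{NeurIPS}, 2020.
\bibitem[CV18]{CV18} B.~Cousins and S.~Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.}, 2018.
\bibitem[DMS15]{DMS15} J.~Dolbeault, C.~Mouhot and C.~Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.}, 2015.
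\bibitem[EL26]{EL26} A.~Eberle and F.~L\"orler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. 2026.
\bibitem[FLL26]{FLL26} Z.~Fan, B.~Li and J.~Lu. Sharp hypocoercive convergence estimates for underdamped Langevin dynamics via the modified $L^2$ method. Preprint, 2026.
\bibitem[FMW16]{FMW16} M.~Fradelizi, M.~Madiman and L.~Wang. Optimal concentration of information content for log-concave densities. In \emph{High Dimensional Probability VII}, 2016.
\bibitem[GKV24]{GKV24} K.~Gatmiry, J.~Kelner and S.~Vempala. Sampling polytopes with Riemannian HMC: faster mixing via the Lewis weights barrier. \emph{COLT}, 2024.
\bibitem[GSTY26]{GSTY26} A.~Gu, B.~Shi, K.~Tian and H.~Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775, 2026.
\bibitem[GKMSZ24]{GKMSZ24} Y.~Gu, N.~Kuang, Y.-A.~Ma, Z.~Song and L.~Zhang. Log-concave sampling from a convex body with a barrier: a robust and unified Dikin walk. \emph{NeurIPS}, 2024.
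\bibitem[KN12]{KN12} R.~Kannan and H.~Narayanan. Random walks on polytopes and an affine interior point method for linear programming. \emph{Math. Oper. Res.}, 2012.
\bibitem[KV24]{KV24} Y.~Kook and S.~Vempala. Gaussian cooling and Dikin walks: the interior-point method for logconcave sampling. \emph{COLT}, 2024.
\bibitem[LLV20]{LLV20} A.~Laddha, Y.~T.~Lee and S.~Vempala. Strong self-concordance and sampling. \emph{STOC}, 2020.
\bibitem[LV18]{LV18} Y.~T.~Lee and S.~Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. \emph{STOC}, 2018.
\bibitem[LPST26]{LPST26} Y.~P.~Liu, R.~Peng, A.~Stepin and C.~Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706, 2026.
\bibitem[LV07]{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 2007.
\bibitem[LW22]{LW22} J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Ann. Appl. Probab.}, 2022.
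\bibitem[MDS20]{MDS20} M.~Michel, A.~Durmus and S.~S\'en\'ecal. Forward event-chain Monte Carlo. \emph{J. Comput. Graph. Statist.}, 2020.
\bibitem[Nar16]{Nar16} H.~Narayanan. Randomized interior point methods for sampling and optimization. \emph{Ann. Appl. Probab.}, 2016.
\bibitem[Nes04]{Nes04} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
\bibitem[NN94]{NN94} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem[PGCP17]{PGCP17} A.~Pakman, D.~Gilboa, D.~Carlson and L.~Paninski. Stochastic bouncy particle sampler. \emph{ICML}, 2017.
\bibitem[SWW24]{SWW24} V.~Srinivasan, A.~Wibisono and A.~Wilson. Fast sampling from constrained spaces using the Metropolis-adjusted mirror Langevin algorithm. \emph{COLT}, 2024.
\bibitem[Tro12]{Tro12} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 2012.
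\bibitem[ZPFP20]{ZPFP20} K.~S.~Zhang, G.~Peyr\'e, J.~Fadili and M.~Pereyra. Wasserstein control of mirror Langevin Monte Carlo. \emph{COLT}, 2020.
\end{thebibliography}

\end{document}
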